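# Uniformly bounded bases of spherical harmonics with nearly optimal constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ and every degree, the real spherical harmonics on $S^d$ have an orthonormal basis bounded by $C\sqrt d\,\log d$, where $C$ is absolute. No bound below $\sqrt{d+1}$ is possible. The main tool is a general theorem on orthonormal bases that are flat with respect to a Bessel family. It also lowers the constant in Rudin's problem on $\mathbb C^k$ from $\exp(\frac12k\log k+O(k))$ to $C\sqrt{k\log k}$, and it proves Shiffman's conjecture on positive line bundles.

## 1. Introduction

Let $\mathcal H_n(S^d)$ be the space of real spherical harmonics of degree $n$. All $L^2$ norms on spheres use normalized surface measure. Put
$$B(d)=\sup_{n\ge0}\ \min_{(Y_j)}\ \max_j\|Y_j\|_\infty ,$$
where the minimum is over real orthonormal bases of $\mathcal H_n(S^d)$. The letters $c,C$ denote positive absolute constants that may change from line to line.

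### Previous results

The question whether $B(d)<\infty$ goes back to Toth and Zelditch [TZ]. Random bases give a bound of order $\sqrt{\log n}$ [BuL]. He, Wang, Zhang and Zhu [HWZZ] proved that $B(d)<\infty$ for all $d\ge3$. Dai and Ran [DR] proved this independently for odd $d$, and treated $\mathcal H_n\oplus\mathcal H_{n+2}$ for even $d\ge 2$. These theorems leave the constant unspecified, and the argument of [HWZZ] loses factors exponential in $d$.

Rudin's problem is the same question for homogeneous holomorphic polynomials on the unit sphere of $\mathbb C^k$. Bourgain solved it for $k=2,3$ [B1, B2]. Gonçalves, Ferreira and Radziwiłł [GFR] and Wang, Zhang and Zhu [WZZ] solved it for all $k$. The explicit bound in [WZZ] is $\exp(\frac12k\log k+O(k))$.

Shiffman [Sh] conjectured that the powers of any positive line bundle on a compact Kähler manifold have uniformly bounded orthonormal bases of holomorphic sections. He constructed a positive proportion of such a basis. Marzo and Ortega-Cerdà [MO] reached any proportion less than one.

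### New results

Our main theorem determines $B(d)$ up to a logarithm.

**Theorem 1.** For every $d\ge3$,
$$\sqrt{d+1}\le B(d)\le C\sqrt d\,\log d .$$

The lower bound is immediate, since every unit vector of $\mathcal H_1(S^d)$ has supremum $\sqrt{d+1}$. The upper bound rests on the following result.

**Theorem 2.** Let $(a_i)$ be a finite family in a real or complex Hilbert space of dimension $r$, and let $A\ge2$. Suppose that
$$|a_i|\le1\quad\text{for all }i,\qquad \sum_i|\langle v,a_i\rangle|^2\le A|v|^2\quad\text{for all }v. \tag{1.1}$$
Then there is an orthonormal basis $(u_j)$ with $\max_{i,j}|\langle u_j,a_i\rangle|\le C\sqrt{(\log A)/r}$.

This is an analogue, for complete bases, of the theorems of Spencer [Sp] and Gluskin [G], which produce one flat vector. The factor $\sqrt{\log A}$ is optimal. To see this, split $\mathbb R^r$ into blocks of dimension $j$ and take a $\frac12$-net of the unit sphere in each block, so that one may take $A=5^j$.

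**Theorem 3.** For $k\ge2$ and $n\ge1$, the homogeneous holomorphic polynomials of degree $n$ on the unit sphere of $\mathbb C^k$ have an orthonormal basis bounded by $C\sqrt{k\log k}$. Every such polynomial satisfies $\|f\|_\infty\ge\sqrt{(k-1)/e}\,\|f\|_2$.

**Theorem 4.** Let $M$ be a compact complex manifold of dimension $k$ with a smooth volume form. Let $\mathcal L$ be a holomorphic line bundle on $M$ with a smooth Hermitian metric. There is a constant $C'$ such that every nonzero space $H^0(M,\mathcal L^n)$, $n\ge1$, has an orthonormal basis with
$$\|s_j\|_\infty^2\le C'n^k/\dim H^0(M,\mathcal L^n).$$
In particular, Shiffman's conjecture holds.

We do not decide whether $B(2)$ is finite. That problem remains open.

### Method

Theorem 2 applies directly when the number of points needed to control the supremum norm is comparable to the dimension of the space. For $\mathcal H_n(S^d)$ this number is too large by a factor $n$. We remove that factor by splitting $\mathcal H_n(S^d)$ into orthogonal pieces carried by families of non-crossing tubes, which we call sheets.

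We do not use the main theorem of [HWZZ], but we borrow three of its devices: the reduction to a sum of squared supremum norms, walls in Plücker coordinates, and a partition coming from a cubic division algebra. We replace its Wilson bases by a multiscale spectral decomposition, and we combine sheets by a random colouring. These changes avoid losses exponential in $d$.

## 2. Flat orthonormal bases

The first lemma is Olevskii's Haar matrix argument [O], in the form of [HWZZ, Lemma 7.2].

**Lemma 2.1.** Let $\|\cdot\|_*$ be a seminorm on an $r$-dimensional Hilbert space. If some orthonormal basis satisfies $\sum_j\|f_j\|_*^2\le rM^2$, then another satisfies $\max_j\|u_j\|_*\le4M$.

*Proof.* For each $j$ with $\|f_j\|_*>M$, choose a power of two with $N_j\le\|f_j\|_*^2/M^2<2N_j$. Since $\sum N_j\le r$, we can form disjoint groups, each consisting of one such $f_j$ and $N_j-1$ basis vectors of seminorm at most $M$. Apply the orthogonal Haar matrix to each group, with $f_j$ attached to the constant column. Each new vector has seminorm at most $\sqrt2M+M\sum_{p\ge1}2^{-p/2}\le4M$. ∎

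In proving Theorem 2 we may assume $A\ge8$. Write $\|u\|_*=\max_i|\langle u,a_i\rangle|$.

**Lemma 2.2.** Under (1.1), there is a random unit vector $u$ such that
$$\|u\|_*^2\le \frac{C_1\log A}{r}\quad\text{almost surely},\qquad \mathbb E|\langle u,v\rangle|^2\ge\frac{|v|^2}{16r}\quad\text{for all }v,$$
where $C_1$ is absolute.

*Proof.* We treat the real case, with $8$ in place of $16$. The complex case follows by using the vectors $a_i$ and $\sqrt{-1}\,a_i$ in the underlying real space. If $r\le3072$, take $u$ uniform on the sphere. So assume $r>3072$.

We use two standard facts about a random vector $Y$ whose density is $e^{-|y|^2/2}$ times an even log-concave function [BrL].

* By Prékopa's theorem, its one-dimensional marginals have the same form. Hence, for unit $v$, $|\langle Y,v\rangle|$ is stochastically dominated by the modulus of a standard Gaussian.
* The Brascamp–Lieb inequality gives $\operatorname{Var}F(Y)\le\mathbb E|\nabla F(Y)|^2$.

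Put $\lambda=\sqrt{2\log(16A)}$. Let $\psi(t)$ equal $1$ for $|t|\le\lambda$, equal $\cos^4(|t|-\lambda)$ for $\lambda\le|t|\le\lambda+\pi/2$, and vanish otherwise. This function is even, log-concave and $C^{1,1}$. Where $\psi>0$, the function $\phi=-\log\psi$ satisfies $0\le\phi''\psi\le4\cdot\mathbf 1_{|t|>\lambda}$ almost everywhere.

Let $X$ have density $p=e^{-V}$ proportional to $e^{-|x|^2/2}\prod_i\psi(\langle x,a_i\rangle)$. Then $\|X\|_*\le\lambda+\pi/2$. Define $Y_i$ in the same way with the $i$-th factor omitted. Since $\mathbb P(|\langle Y_i,a_i\rangle|>\lambda)\le1/(8A)$,
$$\mathbb E\,\phi''(\langle X,a_i\rangle)=\frac{\mathbb E\,(\phi''\psi)(\langle Y_i,a_i\rangle)}{\mathbb E\,\psi(\langle Y_i,a_i\rangle)}\le\frac1A .$$

Now use the Cramér–Rao argument. Let $v$ be a unit vector. The identity $\int\partial_v^2p=0$ and (1.1) give
$$\mathbb E(\partial_vV)^2=\mathbb E\,\partial_v^2V=1+\sum_i\langle v,a_i\rangle^2\,\mathbb E\,\phi''(\langle X,a_i\rangle)\le2 .$$
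Integration by parts gives $\mathbb E[\langle X,v\rangle\,\partial_vV]=1$. By Cauchy–Schwarz, $\mathbb E\langle X,v\rangle^2\ge\frac12$.

Thus $r/2\le\mathbb E|X|^2\le r$ and $\operatorname{Var}|X|^2\le4r$. The event $G=\{r/4\le|X|^2\le2r\}$ therefore fails with probability at most $64/r\le1/48$. Since $\mathbb E\langle X,v\rangle^4\le3$, we get $\mathbb E[\langle X,v\rangle^2\mathbf 1_G]\ge\frac14$. Take $u=X/|X|$, conditioned on $G$. ∎

**Proof of Theorem 2.** By Lemma 2.1, it suffices to find an orthonormal basis with $\sum_j\|u_j\|_*^2\le K\log A$, where $K$ is absolute. We induct on $r$, for all $A\ge8$ at once. Note that $\sum_i|a_i|^2\le Ar$. Let $C_2$ be a large absolute constant.

Suppose first that $r\le C_2A$. Take a Haar-random basis and let $g$ be a standard Gaussian vector. With $p=\lceil\log(Ar)\rceil$,
$$\mathbb E\sum_j\|u_j\|_*^2=\mathbb E\|g\|_*^2\le\Big(\sum_i\mathbb E|\langle g,a_i\rangle|^{2p}\Big)^{1/p}\le2p(Ar)^{1/p}\le K\log A,$$
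provided $K$ is large in terms of $C_2$.

Now suppose $r>C_2A$. Put $J=\lfloor r/2\rfloor$ and $\eta=2C_1(\log A)/r$. Choose $u_1,\dots,u_J$ successively. At each step apply Lemma 2.2 to the projections of the $a_i$ onto the orthogonal complement of the vectors already chosen. Then $\|u_j\|_*^2\le\eta$.

Fix $i$, and let $t_j$ be the squared length of the projection of $a_i$ after $j$ steps. Then $0\le t_{j-1}-t_j\le\eta$. If $t_{j-1}\ge\frac12$, this decrement has conditional mean at least $1/(32r)$. Since $e^{-x}\le1-x/2$ on $[0,1]$, iteration gives
$$\mathbb E\big[e^{-(t_0-t_J)/\eta}\,\mathbf 1_{t_J\ge1/2}\big]\le e^{-J/(64r\eta)}\le e^{-1/(200\eta)}.$$
Put $\theta=1-1/400$. It follows that $\mathbb P(t_J>\theta)\le e^{-1/(400\eta)}$.

At most $2Ar$ indices $i$ have $t_0\ge\frac12$, and $2Ar\,e^{-1/(400\eta)}<1$ if $C_2$ is large. So for some outcome, all the final projections have squared length at most $\theta$. After division by $\sqrt\theta$, they satisfy (1.1) with $A/\theta$ in place of $A$. By induction we can complete the basis so that
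$$\sum_j\|u_j\|_*^2\le C_1\log A+\theta K\log(A/\theta).$$
Since $\theta\log(1/\theta)\le1-\theta$ and $\log A\ge2$, this is at most $K\log A$ when $K\ge800C_1$. ∎

For a finite-dimensional Hilbert space $V$ of functions or sections, let $\operatorname{cost}(V)$ be the minimum of $\sum_j\|u_j\|_\infty^2$ over orthonormal bases. Cost is subadditive under orthogonal sums. By Lemma 2.1, a nonzero $V$ has an orthonormal basis bounded by $4\sqrt{\operatorname{cost}(V)/\dim V}$. Rescaling Theorem 2 gives the following.

**Corollary 2.3.** Let $\Lambda$ be a finite family of linear functionals on $V$, each of norm at most $\rho$, and let $A\ge2$. Suppose that for all $f\in V$,
$$\sum_{\lambda\in\Lambda}|\lambda(f)|^2\le A\rho^2\|f\|_2^2,\qquad \|f\|_\infty\le\omega\max_{\lambda\in\Lambda}|\lambda(f)| .$$
Then $\operatorname{cost}(V)\le C\omega^2\rho^2\log A$.

## 3. Holomorphic applications

**Proof of Theorem 3.** Let $D$ be the dimension of the space. Its reproducing kernel is $D\langle z,w\rangle^n$. For orthonormal $z,v\in\mathbb C^k$, homogeneity gives
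$$|f(z+\zeta v)|\le\sqrt e\,\|f\|_\infty\qquad(|\zeta|\le n^{-1/2}). \tag{3.1}$$

Give $\mathbb{CP}^{k-1}$ the metric $(1-|\langle z,w\rangle|^2)^{1/2}$. A ball of radius $t\le1$ has measure $t^{2k-2}$. Let $\mathcal N$ be a maximal $1/(20\sqrt n)$-separated set. Apply the Schwarz lemma and (3.1) at a maximum point of $|f|$. This gives $\|f\|_\infty\le2\max_{\mathcal N}|f|$.

A ball of radius $t/\sqrt n$ contains at most $(1+40t)^{2k-2}$ points of $\mathcal N$. So the absolute row sums of the Gram matrix of the evaluations on $\mathcal N$ are at most
$$D\sum_{t=0}^\infty(41+40t)^{2k-2}e^{-t^2/2}\le Dk^{Ck}.$$
Corollary 2.3 applies with $\rho^2=D$ and $A=k^{Ck}$. The cost is at most $CDk\log k$, which proves the upper bound.

For the lower bound, Euler's identity and Cauchy's estimate applied to (3.1) give
$$\sum_j|\partial_jf(z)|^2\le n^2|f(z)|^2+en\|f\|_\infty^2\qquad(|z|=1).$$
The formula $\|z^\alpha\|_2^2=(k-1)!\,\alpha!/(k-1+|\alpha|)!$ shows that the left side has integral $n(n+k-1)\|f\|_2^2$. The lower bound follows. ∎

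**Proof of Theorem 4.** Here $c',C'$ may depend on the geometric data, but not on $n$. Near each $x\in M$, choose coordinates $z$ centred at $x$ and a holomorphic frame of $\mathcal L$ of squared length $e^{-\varphi}$, with $|\varphi(z)|\le C'|z|^2$. This can be done uniformly in $x$. On $|z|\le n^{-1/2}$, the length of a section $s$ of $\mathcal L^n$ is then comparable to the modulus of a holomorphic function. The mean value inequality gives
$$|s(x)|^2\le C'n^k\int_{B(x,\,C'n^{-1/2})}|s|^2 .$$

If $|s|$ is maximal at $x$, the Schwarz lemma gives $|s|\ge\frac12\|s\|_\infty$ on $B(x,c'n^{-1/2})$. Use the evaluations on a maximal $c'n^{-1/2}$-separated set. The balls in the display then have bounded overlap, so Corollary 2.3 bounds the cost by $C'n^k$.

If $\mathcal L$ is positive, Riemann–Roch and Kodaira vanishing give $\dim H^0(M,\mathcal L^n)\ge c'n^k$ for large $n$. This proves Shiffman's conjecture. ∎

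## 4. Gaussian beams

The rest of the paper proves the upper bound in Theorem 1. Put $m=d-1\ge2$, $\mathcal H=\mathcal H_n(S^d)$ and $D=\dim\mathcal H\ge n^m/m!$. Write $\|f\|=\|f\|_2$. We may assume $n\ge1$. It suffices to prove
$$\operatorname{cost}(\mathcal H)\le CDd\log^2d. \tag{4.1}$$

By Bernstein's inequality, a $1/(2n)$-net with at most $(Cn)^{d+1}$ points controls the supremum norm on $\mathcal H$ within a factor $2$. So if $\|f\|_\infty\le\rho\|f\|$ on a subspace $V\subset\mathcal H$, Corollary 2.3 gives
$$\operatorname{cost}(V)\le C\rho^2d\log(n+1). \tag{4.2}$$

Let $C_0$ be a large absolute constant, and let $L_1$ be the least power of $16$ with $L_1\ge d^{C_0}$. If $n\le L_1^{48}$, then (4.2) with $\rho^2=D$ proves (4.1). **From now on, $n>L_1^{48}$.**

Until the last line of the proof, $c$ and $C$ do not depend on $C_0$. We choose $C_0$ last. In particular, we use without comment that $L^{Cd}\le e^{L^{1/4}}$ for all $L\ge L_1$.

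Let $Q$ be the space of unoriented two-planes in $\mathbb R^{d+1}$, and let $P_E$ be the orthogonal projection onto $E\in Q$. If $E,F$ have principal angles $\theta_1\le\theta_2$, put
$$\operatorname{dist}(E,F)=\|P_E-P_F\|=\sin\theta_2,\qquad \varrho(E,F)=\sqrt n\,\operatorname{dist}(E,F).$$
For $x\in S^d$, the Euclidean distance $\operatorname{dist}(x,E)$ is $1$-Lipschitz in $E$.

For an orthonormal basis $e_1,e_2$ of $E$, put $\zeta_E(x)=\langle x,e_1\rangle+i\langle x,e_2\rangle$. The space
$$\mathcal B_E=\{\operatorname{Re}(z\zeta_E^n):z\in\mathbb C\}\subset\mathcal H$$
is two-dimensional and does not depend on the basis. Let $\Pi_E$ be the orthogonal projection onto it. A beta integral gives $\|\operatorname{Re}(z\zeta_E^n)\|=|z|/\Gamma$, where
$$\Gamma^2=2\prod_{j=1}^n\Big(1+\frac m{2j}\Big)\le2(n+1)^{m/2}.$$
Hence, for $F\in\mathcal B_E$,
$$|F(x)|\le\Gamma\|F\|\,|P_Ex|^n\le\Gamma\|F\|\,e^{-n\operatorname{dist}(x,E)^2/2}. \tag{4.3}$$

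Let $\mu$ be the invariant measure on $Q$ of total mass $D/2$. Schur's lemma gives $\int_Q\Pi_E\,d\mu=I$.

The standard formula for inner products of beams [HWZZ, Lemma 2.3(ii)], applied in principal bases, gives
$$\operatorname{tr}\Pi_E\Pi_F=2\Big(\frac{\cos\theta_1+\cos\theta_2}2\Big)^{2n}+2\Big(\frac{\cos\theta_1-\cos\theta_2}2\Big)^{2n}.$$
Consequently,
$$\|\Pi_E\Pi_F\|\le2e^{-\varrho(E,F)^2/4}. \tag{4.4}$$

**Lemma 4.1.** A $\varrho$-ball of radius $t\ge2$ contains at most $t^{Cd}$ points that are $1$-separated for $\varrho$. Its $\mu$-measure is at most $t^{Cd}$.

*Proof.* Each plane in the ball has an orthonormal basis within $Ct/\sqrt n$ of a fixed point of $\mathbb R^{2d+2}$, and $P_E$ is a Lipschitz function of the basis. Volume comparison gives the first claim.

If $\varrho(E,F)\le1$, then $\operatorname{tr}\Pi_E\Pi_F\ge2(1-1/n)^n\ge\frac12$. This trace has integral $2$ with respect to $d\mu(E)$, so unit balls have measure at most $4$. The second claim follows. ∎

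For $x\in S^d$, let $\sigma_x$ be the law of $\operatorname{span}(x,v)$, where $v$ is a uniform unit vector in $x^\perp$. For $\Sigma\subset Q$, put $h(\Sigma)=\sup_x\sigma_x(\Sigma)$.

**Lemma 4.2.** For $f\in\mathcal H$ and $x\in S^d$,
$$\Big|\int_\Sigma\Pi_Ef(x)\,d\mu\Big|^2\le Dh(\Sigma)\int_\Sigma\|\Pi_Ef\|^2d\mu\le Dh(\Sigma)\|f\|^2 .$$

*Proof.* The measure $\Gamma^2|P_Ex|^{2n}d\mu(E)$ has total mass $D$. Also, $|P_Ex|^{2n}$ is a constant multiple of the mean of $\langle x,x'\rangle^{2n}$ over $x'\in E\cap S^d$. The invariant probability measure on pairs $(x',E)$ with $x'\in E$ is unique. So our measure is $D$ times an average of the measures $\sigma_{x'}$, and it gives $\Sigma$ mass at most $Dh(\Sigma)$. Now use (4.3) and Cauchy–Schwarz. ∎

## 5. Charts and cubes

### Regions

Put $a=d^{-3}$. The Plücker vector $e_1\wedge e_2$ of a plane is defined up to sign. With the better choice of signs, the distance between two Plücker vectors is $(2-2\cos\theta_1\cos\theta_2)^{1/2}$. This lies between $\operatorname{dist}(E,F)$ and $\sqrt2\operatorname{dist}(E,F)$.

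Let $\mathcal W$ be the set of planes with some Plücker coordinate in $a(\mathbb Z+\frac12)$. Partition $Q\setminus\mathcal W$ into *regions*, according to the nearest point to the Plücker vector in the grid of mesh $a$, taken up to sign. Regions are open and have diameter at most $d^{-2}$. Balls in $Q$ are connected, so a ball that misses $\mathcal W$ lies in one region.

We claim that
$$h\big(\{E:\operatorname{dist}(E,\mathcal W)\le t\}\big)\le Cd^9t. \tag{5.1}$$
We may assume $t\le a/8$. Under $\sigma_x$, each Plücker coordinate has the form $\langle\xi,v\rangle$, with $|\xi|\le1$ and $v$ uniform on $S^m$. It can come within $2t$ of $a(\mathbb Z+\frac12)$ only if $|\xi|\ge a/4$. In that case its density is at most $C\sqrt d/a$, because $m\ge2$. Summing over at most $d^2$ coordinates and $C/a$ thresholds proves (5.1).

### Coordinates

Write $m=2b+r$, with $r=0$ if $m$ is even and $r=3$ if $m$ is odd. This is possible because $d\ge3$.

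In each region choose a plane $E_0$, and identify $E_0=\mathbb C$ and $E_0^\perp=\mathbb C^b\oplus\mathbb R^r$. Every plane of the region is the graph $E_T$ of a real-linear map $T$ with $\|T\|\le1/d$. Write
$$Ty=(\alpha y+\beta\bar y,\ \gamma y),\qquad \alpha,\beta\in\mathbb C^b,\quad\gamma\in M_{r,2}(\mathbb R).$$

The *coordinates* of $T$ are the real and imaginary parts of the entries of $\alpha$ and $\beta$. When $r=3$, they also include the six numbers $\operatorname{tr}(G_j^{\mathsf T}\gamma)$. Here $G_1,\dots,G_6$ is a fixed basis of $M_{3,2}(\mathbb R)$ consisting of matrices of rank two.

For $x=(y,w)\in S^d$ and $\|T\|\le1/d$,
$$\tfrac12|w-Ty|\le\operatorname{dist}(x,E_T)\le|w-Ty|. \tag{5.2}$$
If this distance is at most $1/10$, then $|y|\ge\frac12$. We always have $\operatorname{dist}(E_T,E_{T'})\le\|T-T'\|$. Within a region, these two quantities and the Euclidean distance between coordinate vectors are all comparable, with absolute constants.

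Suppose $y\ne0$, and put $\hat y=y/|y|$. The graphs through $x$ form the affine space $\mathcal F_x=\{T:Ty=w\}$. On it we use the *fibre coordinates* $(\beta,p)\in\mathbb C^b\oplus\mathbb R^r$, where $p=\gamma(i\hat y)$. On $\mathcal F_x$ we have
$$\alpha=\text{const}-\beta\,\bar y/y,\qquad \operatorname{tr}(G_j^{\mathsf T}\gamma)=\text{const}+\langle p,G_j(i\hat y)\rangle. \tag{5.3}$$

Put $\kappa=2\cdot4^b/|S^m|$, so that $c\le\kappa\le(Cd)^{m/2}$. Then
$$\frac\kappa2\le\frac{d\sigma_x}{d\beta\,dp}\le\kappa\qquad\text{on }\mathcal F_x\cap\{\|T\|\le1/d\}. \tag{5.4}$$
To see this, note that $E_T\cap x^\perp$ is spanned by $(i\hat y,0)+\xi$, where $\xi=P_{x^\perp}(0,T(i\hat y))$. Thus $\xi$ is a gnomonic coordinate on the projective space of $x^\perp$, and
$$d\sigma_x=2|S^m|^{-1}(1+|\xi|^2)^{-d/2}\,d\xi .$$
The maps $(\beta,p)\mapsto T(i\hat y)$ and $T(i\hat y)\mapsto\xi$ have Jacobians $4^b$ and $|y|$. Finally, $|\xi|\le1/d$ and $|y|\ge(1+d^{-2})^{-1/2}$. This proves (5.4).

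### Cubes

Put $L_{k+1}=L_k^2$ and $\ell_k=L_k/\sqrt n$. Choose $k_*$ with $n^{1/8}<L_{k_*}\le n^{1/4}$.

In each chart, a *$k$-cube* is an open cube of the coordinate grid $\ell_k\mathbb Z^{2m}$. The *$k$-margin* is the closed set on which some coordinate is within $L_k^{3/4}/\sqrt n$ of $\ell_k\mathbb Z$. The *core* $q^\circ$ of a $k$-cube $q$ is $q$ minus the $k$-margin. We write $L_q=L_k$, and we regard cubes as subsets of $Q$.

Define a finite family $\mathcal Q$ of cubes as follows. Start with all $k_*$-cubes that lie in their region and have distance at least $n^{-1/8}$ from $\mathcal W$. Whenever a $k$-cube $q$ with $k\ge2$ is included, include its *children*, the $(k-1)$-cubes contained in $q^\circ$. Since $L_{k-1}$ divides $L_k^{3/4}$, the children tile $q^\circ$ up to their boundaries.

Let $q^*$ be $q$ minus the cores of its children. Thus $q^*=q$ when $k=1$. Two distinct cubes of $\mathcal Q$ are disjoint unless one descends from the other. Moreover,
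$$\operatorname{diam}_\varrho q\le C\sqrt d\,L_q,\qquad \varrho(q^\circ,Q\setminus q)\ge cL_q^{3/4}. \tag{5.5}$$

**Lemma 5.1.**

1. In any axis-parallel cube of side at least $\ell_k$ in fibre coordinates, the $k$-margin occupies a proportion at most $CdL_k^{-1/4}$ of the volume.
2. If $Z$ is the union of the cores of the $k_*$-cubes in $\mathcal Q$, then $h(Q\setminus Z)\le n^{-1/64}$.

*Proof.* By (5.3), each of the $2m$ coordinates is an affine function on $\mathcal F_x$ with some partial derivative of modulus at least $c$. Integrating first in that direction proves (1).

For (2), the planes within $2n^{-1/8}$ of $\mathcal W$ contribute at most $Cd^9n^{-1/8}$, by (5.1). Every other plane outside $Z$ lies in the $k_*$-margin of its region. In each chart, tile $\mathcal F_x$ by cubes of side $\ell_{k_*}$. A tile containing such a plane lies in the region. By (1), (5.4) and the disjointness of the regions, these planes contribute at most $CdL_{k_*}^{-1/4}\le Cdn^{-1/32}$. ∎

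## 6. A localized orthogonal decomposition

**Proposition 6.1.** There is an orthogonal decomposition $\mathcal H=R\oplus\bigoplus_{q\in\mathcal Q}H_q$ such that
$$\|f\|_\infty^2\le4Dn^{-1/64}\|f\|^2\qquad(f\in R), \tag{6.1}$$
$$\int_{Q\setminus q^*}\|\Pi_Ef\|\,e^{\varrho(E,q)}\,d\mu(E)\le e^{-L_q^{1/3}}\|f\|\qquad(f\in H_q). \tag{6.2}$$

*Proof.* **Step 1: local spaces.** Put $S_q=\int_{q^\circ}\Pi_E\,d\mu$, so that $0\le S_q\le I$. We define spaces $W_q,U_q,V_q$ by induction on the level.

Let $W_q$ be the sum of the spaces $V_{q'}$ over the children $q'$ of $q$. Compress $S_q$ to $W_q^\perp$, and let $U_q$ be the span of the eigenvectors with eigenvalue at least $e^{-L_q}$. Put $V_q=W_q\oplus U_q$. By construction,
$$u\perp V_q\quad\Longrightarrow\quad\int_{q^\circ}\|\Pi_Eu\|^2d\mu\le e^{-L_q}\|u\|^2. \tag{6.3}$$

We claim that every $u\in V_q$ has a representation
$$u=\int_{q^\circ}F_E\,d\mu,\qquad F_E\in\mathcal B_E,\qquad \int_{q^\circ}\|F_E\|\,d\mu\le e^{2L_q}\|u\|. \tag{6.4}$$
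Call the last integral the *mass* of the representation. If (6.4) holds for $q'$ and $q''$, then (4.4) gives, for unit vectors $u'\in V_{q'}$ and $u''\in V_{q''}$,
$$|\langle u',u''\rangle|\le2\exp\big(2L_{q'}+2L_{q''}-\varrho(q'^\circ,q''^\circ)^2/4\big). \tag{6.5}$$

Assume (6.4) for the children of $q$, and put $L=L_q$. There are at most $L^m$ children. For two distinct children, the bound (6.5) is at most $2\exp(4L^{1/2}-cL^{3/4})$, by (5.5). Hence $\sum\|u_{q'}\|^2\le2\|\sum u_{q'}\|^2$ whenever $u_{q'}\in V_{q'}$. So every $w\in W_q$ has a representation of mass at most $e^{3\sqrt L}\|w\|$.

Every $u\in U_q$ equals $S_qv-P_{W_q}S_qv$ for some $v$ with $\|v\|\le e^L\|u\|$. It therefore has a representation of mass at most $(\mu(q)+e^{3\sqrt L})e^L\|u\|$. Since $\mu(q)\le L^{Cd}$, this proves (6.4).

**Step 2: localization of $U_q$.** Let $u\in U_q$ be a unit vector and put $L=L_q$. For $E\notin q$, the distance $t=\varrho(E,q^\circ)$ is at least $cL^{3/4}$. By (6.4) and (4.4),
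$$\|\Pi_Eu\|\,e^{\varrho(E,q)}\le2e^{2L+t-t^2/4}\le e^{-t^2/8}.$$
By Lemma 4.1, the integral of this over $Q\setminus q$ is at most $e^{-L}$.

For each child $q'$ we have $u\perp V_{q'}$. By (6.3) and Cauchy–Schwarz, the cores of the children contribute at most $L^{Cd}e^{-\sqrt L/2}$. Thus (6.2) holds for $u$, with an extra factor $\frac12$ on the right. In particular,
$$\int_Q\|\Pi_Eu\|\,e^{\varrho(E,q)}d\mu\le\mu(q)+1\le e^{L_q}. \tag{6.6}$$

**Step 3: symmetric (Löwdin) orthogonalization.** Let $\iota$ be the sum map from the external orthogonal sum $\bigoplus_qU_q$ to $\mathcal H$. Write $\iota^*\iota=I+X$. The block $X_{q''q'}$ vanishes unless $q'$ and $q''$ are disjoint. In that case, put $t=\varrho(q'^\circ,q''^\circ)$. By (5.5), $t\ge c\max(L_{q'},L_{q''})^{3/4}$.

Fix $q$. Define weights and a norm on the external sum by
$$w_{q'}=\exp\Big(L_{q'}+\sup_{E\in q'}\varrho(E,q)\Big),\qquad \|v\|_w=\sum_{q'}w_{q'}\|v_{q'}\| .$$
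By (6.6) and the triangle inequality,
$$\int_Q\|\Pi_E\,\iota v\|\,e^{\varrho(E,q)}d\mu\le\|v\|_w . \tag{6.7}$$

For disjoint $q',q''$ we have $w_{q''}/w_{q'}\le e^{t+CdL_{q''}}$. So (6.5) gives $\|X_{q''q'}\|\,w_{q''}/w_{q'}\le e^{-t^2/8}$.

Fix $q'$ and consider the cubes $q''$ disjoint from it with $t\le j$. They occupy at most $j$ levels and lie in a $\varrho$-ball of radius $3j^2$. By Lemma 4.1 there are at most $j^{Cd}$ of them. Summing over $j\ge cL_{q'}^{3/4}$ gives
$$\sum_{q''}\|X_{q''q'}\|\,w_{q''}\le e^{-2L_{q'}}w_{q'} .$$

Thus $X$ has operator norm at most $\frac12$ for $\|\cdot\|_w$. Its spectral radius is then at most $\frac12$, so $\tilde\iota=\iota(I+X)^{-1/2}$ is a well-defined isometry. It does not depend on the cube $q$ used in the weights.

Put $H_q=\tilde\iota\,U_q$. For $u\in U_q$, the binomial series and $w_q=e^{L_q}$ give
$$\|(I+X)^{-1/2}u-u\|_w\le2\|Xu\|_w\le2e^{-L_q}\|u\| .$$
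Together with (6.7) and Step 2, this proves (6.2).

**Step 4: the remainder.** Let $R$ be the orthogonal complement of the range of $\iota$. A function $f\in R$ is orthogonal to every $V_q$. By (6.3) and Lemma 4.1,
$$\int_Z\|\Pi_Ef\|^2d\mu\le n^{Cd}e^{-n^{1/8}}\|f\|^2\le n^{-1}\|f\|^2 .$$
Apply Lemma 4.2 to $Z$ and to $Q\setminus Z$, and use Lemma 5.1(2). This proves (6.1). ∎

Put $t_q(x)=\sqrt n\,\inf_{E\in q}\operatorname{dist}(x,E)$. We record two consequences:
$$\dim H_q\le L_q^{Cd},\qquad |f(x)|\le\Gamma L_q^{Cd}e^{-t_q(x)}\|f\|\quad(f\in H_q). \tag{6.8}$$
For the first, (6.2) gives $\int_q\|\Pi_Ef\|^2d\mu\ge\frac12$ for each unit $f\in H_q$. Summing over an orthonormal basis gives $\dim H_q\le4\mu(q)$. The second follows from $f=\int\Pi_Ef\,d\mu$, (4.3), (6.2) and the inequality
$$e^{-n\operatorname{dist}(x,E)^2/2}\le2e^{\varrho(E,q)-t_q(x)}.$$

## 7. Sheets

The next lemma is needed only when $r=3$. Its proof is adapted from [HWZZ, Lemma 6.3].

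**Lemma 7.1.** Let $K_0\ge1$ and $0<\ell\le\delta$. Use the above coordinates on $M_{3,2}(\mathbb R)$. The points of a translate of $\ell\mathbb Z^6$ in a cube of side $\delta$ can be split into at most $C(K_0)(\delta/\ell)^3$ classes, so that distinct points of one class satisfy
$$|(\gamma-\gamma')y|\ge K_0\ell|y|\qquad(y\in\mathbb R^2).$$

*Proof.* After translating and scaling, the cube is the unit cube and $\delta=1$.

There is a full lattice $\mathcal O\subset M_3(\mathbb R)$ whose nonzero elements satisfy $|\det|\ge1$. Indeed, take an order in a central division algebra of degree three over $\mathbb Q$. Such an algebra splits over $\mathbb R$, and the determinant is its reduced norm. An explicit example is in [HWZZ, Lemma 6.2].

Put $t=\sqrt{K_1\ell}$, with $K_1$ large in terms of $K_0$. If $t>1$, use singletons. Otherwise, for each $\gamma$ choose $[P,w]\in t\mathcal O$ within $Ct$ of $[\gamma,0]$, where $w$ is the third column. Classify $\gamma$ by the half-open cube of the $\ell$-grid containing $\gamma-P$. There are at most $(Ct/\ell)^6\le CK_1^3\ell^{-3}$ classes.

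Let $\gamma\ne\gamma'$ lie in one class. Every coordinate of $(\gamma-\gamma')-(P-P')$ has modulus less than $\ell$, so $P\ne P'$. Let $s_1\ge s_2$ be the singular values of $P-P'$. Since $s_1\le C$ and $|w-w'|\le Ct$,
$$t^3\le|\det[P-P',\,w-w']|\le s_1s_2|w-w'|\le Cts_2 .$$
Hence $s_2\ge cK_1\ell$, and $|(\gamma-\gamma')y|\ge(cK_1-C)\ell|y|$. ∎

The *depth* of $q\in\mathcal Q$ is the least $\nu\ge1$ with $\operatorname{dist}(q,\mathcal W)\ge L_1^{-\nu}$. Fix a level $k$ and a depth $\nu$ that occur together. Until the final summation, "cube" means a cube of $\mathcal Q$ with this level and depth. Put
$$L=L_k,\qquad \ell=\ell_k,\qquad \delta=L_1^{-\nu-1},\qquad \eta_\nu=\min(1,L_1^{2-\nu}),$$
$$\varepsilon_1=1,\qquad \varepsilon_k=dL_k^{-1/8}\ \ (k\ge2),\qquad \rho^2=D\kappa\ell^m\varepsilon_k .$$

We have $\delta\ge L_1^{-2}n^{-1/8}\ge n^{-1/6}$. Hence $\sqrt d\,\ell\le\delta$, and each cube has diameter at most $\delta$. Also
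$$\rho^2\ge c\,n^{m/2}L^{m-1}/m!\ge\Gamma^2. \tag{7.1}$$

Put two cubes in the same *bundle* if they lie in the same region, their centres have the same $\beta$, and the $\gamma$-parts of their centres lie in the same half-open cube of the $\delta$-grid.

If $r=0$, a *sheet* is a bundle. If $r=3$, split each bundle into sheets by applying Lemma 7.1 to the $\gamma$-parts of the centres, with a large absolute $K_0$. In both cases a bundle contains at most $C(\delta/\ell)^r$ sheets.

A cube or sheet *passes within $t$ of $x$* if it contains a plane $E$ with $\operatorname{dist}(x,E)\le t$.

**Lemma 7.2.** Let $s$ be a sheet and $x\in S^d$.

1. Any two cubes of $s$ with $t_q(x)\le L$ are at $\varrho$-distance at most $L^2$.
2. For $t\ge L$, at most $t^{Cd}$ cubes of $s$ have $t_q(x)\le t$.
3. The set $\Sigma_s=\bigcup_{q\in s}q^*$ satisfies $Dh(\Sigma_s)\le C\rho^2$.
4. Two planes of $s$ within $2\delta$ of $x$ are at distance at most $C_3\delta$, where $C_3$ is absolute.
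5. Put $C_4=2C_3+6$. At most $N:=C_5\eta_\nu/(\kappa\ell^m)$ sheets pass within $C_4\delta$ of $x$, where $C_5\ge1$ is absolute.

*Proof.* Write $x=(y,w)$ in the relevant chart.

(1) Let $E_T,E_{T'}$ be planes of $s$ within $2\ell$ of $x$. By (5.2), $|(T-T')\hat y|\le16\ell$. Their $\gamma$-parts are within $C\ell$ of those of the centres of their cubes. Since $K_0$ is large, the two centres have the same $\gamma$. Also $|\beta-\beta'|\le\sqrt d\,\ell$, and hence $|\alpha-\alpha'|\le(16+\sqrt d)\ell$. So $\varrho(E_T,E_{T'})\le C\sqrt d\,L\le L^2$.

(2) If $t>\sqrt n/20$, apply Lemma 4.1 to all of $Q$. Otherwise, let $T_q$ be the centre of $q$. Distinct centres in $s$ have either different $\gamma$, or the same $\beta,\gamma$ and different $\alpha$. In both cases $|(T_q-T_{q'})\hat y|\ge\ell$. For the cubes being counted, the points $T_q\hat y\in\mathbb R^m$ lie in a ball of radius $C(t+\sqrt d\,L)/\sqrt n$. Compare volumes.

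(3) By the proof of (1), the planes of $s$ through any given point have $\beta$ in one cube of side $\ell$ and $\gamma$ in one cube of side $\ell$. Since $r\le3$, they are covered by $C$ axis-parallel cubes of side $\ell$ in fibre coordinates. For $k=1$, apply (5.4). For $k\ge2$, each $q^*$ lies in the union of the $k$-margin and the $(k-1)$-margin. Lemma 5.1(1) then supplies the extra factor $C\varepsilon_k$.

(4) Here $|(T-T')\hat y|\le16\delta$, $|\beta-\beta'|\le\delta$ and $\|\gamma-\gamma'\|\le C\delta$. Hence also $|\alpha-\alpha'|\le17\delta$.

(5) Suppose a bundle contains a plane $E_{T_0}$ within $C_4\delta$ of $x$. Let $\Omega$ be the set of $T\in\mathcal F_x$ such that $\beta$ lies in the bundle's $\beta$-cube and $|p-\gamma_0(i\hat y)|\le\delta$.

For $T\in\Omega$, (5.2) gives $|(T-T_0)\hat y|\le C\delta$. It follows that $\|T-T_0\|\le C\delta<L_1^{-\nu}$. So $\Omega$ lies in the region, and (5.4) gives $\sigma_x(\Omega)\ge c\kappa\ell^{2b}\delta^r$.

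A plane belongs to $\Omega$ for at most $C$ bundles. Indeed, it determines the region and the $\beta$-cube, and it determines the $\delta$-cube up to $C$ choices. If $\nu\ge2$, every $\Omega$ lies within $2L_1^{1-\nu}$ of $\mathcal W$. By (5.1), the union of the sets $\Omega$ has $\sigma_x$-measure at most $C\eta_\nu$. This bound is trivial for $\nu=1$.

So at most $C\eta_\nu/(\kappa\ell^{2b}\delta^r)$ bundles occur. Each contains at most $C(\delta/\ell)^r$ sheets. ∎

The next lemma removes the factor $n$: its Bessel bound depends only on $L$ and $d$.

**Lemma 7.3.** On $H_s=\bigoplus_{q\in s}H_q$ there is a finite family $\Lambda_s$ of linear functionals, each of norm at most $C\rho$, with the following properties. Put $\|f\|_s=\max_{\lambda\in\Lambda_s}|\lambda(f)|$. For every $f=\sum_qf_q\in H_s$,
$$\sum_{\lambda\in\Lambda_s}\lambda(f)^2\le L^{Cd}\rho^2\|f\|^2,\qquad \|f\|_\infty\le6\|f\|_s,\qquad \Gamma\|f_q\|\le L^{Cd}\|f\|_s. \tag{7.2}$$

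*Proof.* For $q,q'\in s$, write $q'\sim q$ if $\varrho(q,q')\le L^2$. Each cube has at most $L^{Cd}$ such neighbours. Put $g_q=\sum_{q'\sim q}f_{q'}$.

**Step 1: polynomial approximation.** Fix $E_1\in q$ and put $M=\min(n,L^5)$. Let $\mathcal P_q$ be the space of functions $\operatorname{Re}(\zeta_{E_1}^{n-M}P)$ on $S^d$, where $P$ is a complex homogeneous polynomial of degree $M$. This space does not depend on the basis of $E_1$.

Let $E\in q'$ with $q'\sim q$. Put $\vartheta=\operatorname{dist}(E,E_1)\le2L^2/\sqrt n$ and $\tau=\operatorname{dist}(x,E_1)$. In principal bases, $\zeta_E=\zeta_{E_1}+\xi$ for a linear form $\xi$, and
$$|\zeta_{E_1}(x)|\le1-\tau^2/2,\qquad |\xi(x)|\le\vartheta^2+2\vartheta\tau .$$
If $M<n$, then
$$\sum_{j>M}\binom nj|\zeta_{E_1}|^{n-j}|\xi|^j\le2^{-M}\big(|\zeta_{E_1}|+2|\xi|\big)^n\le2^{-L^5}e^{10n\vartheta^2}\le e^{-L}.$$
If $M=n$, the sum is empty. So every $F\in\mathcal B_E$ is within $e^{-L}\Gamma\|F\|$ of $\mathcal P_q$ in supremum norm.

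**Step 2: a norming set.** We use the classical device of Fekete points for powers. The $L$-th powers of elements of $\mathcal P_q$ span a space of dimension $N_0\le(L+1)(LM+1)^{d+1}\le L^{Cd}$. Let $\mathcal N_q\subset S^d$ be a set of $N_0$ points maximizing the modulus of the evaluation determinant of this space. Its Lagrange functions are bounded by $1$. Hence
$$\|v\|_\infty\le N_0^{1/L}\max_{\mathcal N_q}|v|\le2\max_{\mathcal N_q}|v|\qquad(v\in\mathcal P_q). \tag{7.3}$$

**Step 3: the functionals.** Let $\Lambda_s$ consist of

* $f\mapsto\rho\langle f,e\rangle$, for $e$ in a fixed orthonormal basis of each $H_q$, $q\in s$;
* $f\mapsto g_q(x)$, for $q\in s$ and $x\in\mathcal N_q$.

The first kind, together with (6.8) and (7.1), gives the third inequality in (7.2).

For the second kind, split $g_q=\int\Pi_Eg_q\,d\mu$ into integrals over $\Sigma_s$ and its complement. Use Lemmas 4.2 and 7.2(3) on $\Sigma_s$, and (4.3) and (6.2) on the complement. This gives
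$$|g_q(x)|\le C\rho\|g_q\|+\Gamma e^{-L^{1/3}}\sum_{q'\sim q}\|f_{q'}\|\le C\rho\|g_q\| .$$
So every functional has norm at most $C\rho$. Since $\sum_q\|g_q\|^2\le L^{Cd}\|f\|^2$, the first inequality in (7.2) follows.

**Step 4: the supremum norm.** Write each $f_{q'}$ as $\int\Pi_Ef_{q'}\,d\mu$. Apply Step 1 on $q'$ and (6.2) off $q'$. The distance in supremum norm from $g_q$ to $\mathcal P_q$ is then at most
$$\Gamma\sum_{q'\sim q}\big(\mu(q')e^{-L}+e^{-L^{1/3}}\big)\|f_{q'}\|\le\|f\|_s .$$
By (7.3), $\|g_q\|_\infty\le5\|f\|_s$.

Fix $x\in S^d$. By (6.8) and Lemma 7.2(2),
$$\sum_{q:\ t_q(x)>L}|f_q(x)|\le L^{Cd}\|f\|_s\sum_{t=L}^\infty(t+1)^{Cd}e^{-t}\le\|f\|_s .$$
If no cube has $t_q(x)\le L$, this bounds $|f(x)|$. If some $q$ has $t_q(x)\le L$, then every such cube is a neighbour of $q$, by Lemma 7.2(1). Hence $|f(x)|\le|g_q(x)|+\|f\|_s\le6\|f\|_s$. ∎

## 8. Combining the sheets

Let $\mathcal C$ be a set of cubes. For $x\in S^d$, count the sheets that contain a cube of $\mathcal C$ passing within $\delta$ of $x$. Let $\omega(\mathcal C)$ be the maximum of this count over $x$. We claim that
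$$\operatorname{cost}\Big(\bigoplus_{q\in\mathcal C}H_q\Big)\le C\,\omega(\mathcal C)^2\rho^2d\log L. \tag{8.1}$$

To prove this, write $f=\sum_sf_s$ with $f_s\in H_s$, and use all the functionals $f\mapsto\lambda(f_s)$ with $\lambda\in\Lambda_s$. The spaces $H_s$ are orthogonal, so the Bessel bound in (7.2) is unchanged.

Put $\|f\|_*=\max_s\|f_s\|_s$. At a point $x$, each counted sheet contributes at most $6\|f\|_*$. In the other sheets, every cube of $\mathcal C$ has $t_q(x)\ge\sqrt n\,\delta\ge n^{1/3}$. By (6.8) and (7.2), these cubes contribute at most $n^{Cd}e^{-n^{1/3}}\|f\|_*\le\|f\|_*$ in total. Corollary 2.3 now gives (8.1).

**Lemma 8.1.** Put $K=\log(1/\delta)$. The cubes can be partitioned into sets $\mathcal C$ with $\sum_{\mathcal C}\omega(\mathcal C)^2\le CNK$.

*Proof.* We have $\eta_\nu\ge n^{-1/8}$ and $\kappa\ell^m\le n^{-2/5}$. Hence $N\ge n^{1/4}\ge d^2K$.

Colour the sheets independently and uniformly with $J=\lceil N/K\rceil$ colours. Each cube takes the colour of its sheet. Let $Z_j(x)$ be the number of sheets of colour $j$ passing within $C_4\delta$ of $x$. By Lemma 7.2(5), this is a sum of independent indicators with total mean at most $K$. Therefore
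$$\mathbb Ee^{Z_j(x)}\le e^{2K},\qquad \mathbb Ee^{2Z_j(x)}\le e^{7K}. \tag{8.2}$$

Call a cube of colour $j$ *crowded* if it passes within $\delta$ of some $x'\in S^d$ such that more than $13K$ sheets of colour $j$ pass within $\delta$ of $x'$. For each colour, the uncrowded cubes form one set of our partition. Each of these sets has $\omega\le13K$, so together they contribute at most $J(13K)^2\le CNK$.

It remains to group the crowded cubes. Fix $x$. Let $Y_j(x)\le Z_j(x)$ be the number of sheets of colour $j$ that have a crowded cube passing within $2\delta$ of $x$.

For each sheet $s$ passing within $2\delta$ of $x$, fix in advance a plane $E_s$ of $s$ within $2\delta$ of $x$. Fix also a $\delta$-net of the circle $E_s\cap S^d$ with at most $7/\delta$ points.

Suppose $s$ is counted by $Y_j(x)$, with witness $x'$. By Lemma 7.2(4), $\operatorname{dist}(x',E_s)\le(C_3+2)\delta$. So $x'$ is within $(2C_3+5)\delta$ of a net point $x''$, and $Z_j(x'')>13K$. Conditionally on $s$ having colour $j$, the probability that such a net point exists is at most $(7/\delta)e^{1+2K-13K}$, by (8.2). Summing over $s$ gives
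$$\mathbb P(Y_j(x)>0)\le\frac NJ\cdot7e^{1-10K}\le e^{-9K}.$$
By Cauchy–Schwarz and (8.2),
$$\mathbb Ee^{Y_j(x)}\le1+e^{-K}\le1+d^{-2}.$$

Split the colours into $\lceil J/d^2\rceil$ blocks of size at most $d^2$. The crowded cubes of each block form one further set $\mathcal C$.

The indicators of the events "$s$ has colour $j$" are negatively associated [JP, DuR]. This implies that, for nonnegative increasing functions of disjoint sets of these indicators, the mean of the product is at most the product of the means. Each $Y_j(x)$ is an increasing function of the indicators for colour $j$. Hence
$$\mathbb E\exp\Big(\sum_{j\in\text{block}}Y_j(x)\Big)\le(1+d^{-2})^{d^2}\le e .$$

Take a $\delta$-net of $S^d$ with at most $(3/\delta)^{d+1}$ points. Then $\omega(\mathcal C)$ is at most the maximum of $\sum_{j\in\text{block}}Y_j(x)$ over this net. Thus $\mathbb Ee^{\omega(\mathcal C)}\le e(3/\delta)^{d+1}$, and so $\mathbb E\,\omega(\mathcal C)^2\le Cd^2K^2$.

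The expected total contribution of the blocks is at most $C\lceil J/d^2\rceil d^2K^2\le CNK$. Some colouring achieves this bound. ∎

**Proof of Theorem 1.** We have $N\rho^2=C_5D\eta_\nu\varepsilon_k$ and $K=(\nu+1)\log L_1$. By (8.1) and Lemma 8.1, the sum of the spaces $H_q$ of level $k$ and depth $\nu$ has cost at most
$$CNK\rho^2d\log L_k\le CDd\,\big(\varepsilon_k\log L_k\big)\,\eta_\nu(\nu+1)\log L_1 .$$
The two series satisfy
$$\sum_k\varepsilon_k\log L_k\le2\log L_1,\qquad \sum_\nu\eta_\nu(\nu+1)\le C .$$
By (4.2) and (6.1), $\operatorname{cost}(R)\le CDd\,n^{-1/64}\log(n+1)\le CDd$. Therefore
$$\operatorname{cost}(\mathcal H)\le CDd\log^2L_1 .$$
Since $L_1\le16d^{C_0}$ and $C_0$ is absolute, this is (4.1). Lemma 2.1 gives a real orthonormal basis of $\mathcal H_n(S^d)$ bounded by $C\sqrt d\,\log d$. ∎

## References

[B1] J. Bourgain, Applications of the spaces of homogeneous polynomials to some problems on the ball algebra, *Proc. Amer. Math. Soc.* 93 (1985), 277–283.

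[B2] J. Bourgain, On uniformly bounded bases in spaces of holomorphic functions, *Amer. J. Math.* 138 (2016), 571–584.

[BrL] H. J. Brascamp and E. H. Lieb, On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, *J. Funct. Anal.* 22 (1976), 366–389.

[BuL] N. Burq and G. Lebeau, Injections de Sobolev probabilistes et applications, *Ann. Sci. Éc. Norm. Supér.* 46 (2013), 917–962.

[DR] F. Dai and J. Ran, Uniformly bounded real orthonormal bases of spherical harmonics and spherical polynomials, arXiv:2612.12442.

[DuR] D. Dubhashi and D. Ranjan, Balls and bins: a study in negative dependence, *Random Structures Algorithms* 13 (1998), 99–124.

[G] E. D. Gluskin, Extremal properties of orthogonal parallelepipeds and their applications to the geometry of Banach spaces, *Math. USSR-Sb.* 64 (1989), 85–96.

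[GFR] F. Gonçalves, J. P. Ferreira and M. Radziwiłł, Uniformly bounded orthonormal bases of homogeneous polynomials on the complex sphere, arXiv:2610.14160.

[HWZZ] M. He, P. Wang, F. Zhang and Z. Zhu, Uniformly bounded real spherical harmonic bases in dimensions three and higher, arXiv:2611.41316.

[JP] K. Joag-Dev and F. Proschan, Negative association of random variables with applications, *Ann. Statist.* 11 (1983), 286–295.

[MO] J. Marzo and J. Ortega-Cerdà, Uniformly bounded orthonormal polynomials on the sphere, *Bull. Lond. Math. Soc.* 47 (2015), 883–891.

[O] A. M. Olevskii, *Fourier Series with Respect to General Orthogonal Systems*, Springer, 1975.

[Sh] B. Shiffman, Uniformly bounded orthonormal sections of positive line bundles on complex manifolds, *Contemp. Math.* 644 (2015), 227–240; arXiv:1404.1508.

[Sp] J. Spencer, Six standard deviations suffice, *Trans. Amer. Math. Soc.* 289 (1985), 679–706.

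[TZ] J. A. Toth and S. Zelditch, Riemannian manifolds with uniformly bounded eigenfunctions, *Duke Math. J.* 111 (2002), 97–132.

[WZZ] P. Wang, F. Zhang and Z. Zhu, Rudin's problem on uniformly bounded homogeneous orthonormal bases, arXiv:2610.29946.
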